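\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{{\bf Y}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\W}{{\bf W}}
\newcommand{\M}{{\bf M}}
\newcommand{\D}{{\bf D}}
\newcommand{\RS}{{\bf S}}
\newcommand{\RR}{{\bf R}}
\newcommand{\oS}{\overline{\bf S}}
\newcommand{\Cond}{{\bf (C0)}}
\newcommand{\CondTwo}{{\bf (C1)}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\dtv}{d_{\rm TV}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

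\title[Universality in total variation]{Universality of sample covariance matrices in total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\RS=\X\X\tp$, where $\X$ is an $n\times N$ matrix of i.i.d.\ standardized entries with a smooth density and $N\ge C_0n$. We prove that universality holds for the whole matrix, in total variation, and hence for all of its statistics at once. If the first four moments of the entries are Gaussian, the sample correlation matrix is within distance $O(N^{-1/2})$ of its Gaussian counterpart. The distance is $O(n/N)$ if only the third moment vanishes, and $O(n/\sqrt N)$ in general. For $\RS$ itself we find necessary and sufficient conditions for the distance to the Wishart law to vanish. Under these conditions the entire matrix of eigenvectors is asymptotically Haar distributed. Earlier total variation approximations for non-Gaussian entries required $N\gg n^3$. The method also proves the conjectured universality of mutual information in extensive-rank matrix denoising, in an explicit range of signal-to-noise ratios.
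\end{abstract}

\maketitle

\section{Introduction and main result}

Spectral statistics of a large random matrix tend to forget the law of its entries, apart from a few moments. This universality is normally established one statistic at a time, starting from a local law for the resolvent; see \cite{EY}. For Wigner matrices, G\"otze, Naumov and Tikhomirov \cite{GNT}, building on \cite{Agg}, proved the local semicircle law with the optimal error, up to logarithms, assuming four moments only. They deduced a rate of convergence of the spectral distribution, rigidity of eigenvalues and delocalization of eigenvectors.

The strongest possible explanation of such results would be that the matrix can be coupled with a Gaussian one so that the two are \emph{equal} with high probability. For Wigner matrices this is false, since one can look at the entries. We show that it is true for the other classical ensemble.

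Let $\X=[X_{jk}]$ be a real $n\times N$ matrix with i.i.d.\ entries of mean zero and variance one. Put
\[
\RS:=\X\X\tp,\qquad \D:=\operatorname{diag}(S_{11},\dots,S_{nn}),\qquad \RR:=\D^{-1/2}\RS\D^{-1/2}.
\]
Thus $N^{-1}\RS$ is the sample covariance matrix and $\RR$ is the sample correlation matrix, with known mean. After normalization their spectra follow the Marchenko--Pastur law if $N/n$ converges, and the semicircle law if $N/n\to\infty$; see \cite{BY} for the latter. We write $\RS_G$ and $\RR_G$ for the same matrices built from independent standard Gaussian entries.

Many individual statistics of $\RS$ are known to be universal. The four moment theorem of Tao and Vu \cite{TV} covers smooth functions of boundedly many eigenvalues. Pillai and Yin \cite{PY} obtained bulk and edge universality without moment matching, and boundedly many eigenvector components are treated in \cite{BKYY}. The question of the sense in which the eigenvector matrix is close to a Haar matrix goes back to Silverstein \cite{Sil}.

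Much less is known about the law of $\RS$ as a whole. The Wishart matrix $\RS_G$ is close in total variation to a shifted and rescaled GOE matrix exactly when $N\gg n^3$; see \cite{JL,BDER}. Bubeck and Ganguly \cite{BG} extended this, up to logarithms, to the off-diagonal part of $\RS$ for log-concave entries. Related Wasserstein bounds are given in \cite{FK,Mik}, and the regimes below $n^3$ are described for Gaussian entries in \cite{CW}. We are not aware of any total variation comparison of non-Gaussian with Gaussian entries below $N=n^3$. Here we carry out this comparison down to $N$ proportional to $n$.

\subsection{Notations}
We denote by $\nu$ the law of $X_{11}$, by $\mu_p:=\E X_{11}^p$ its moments, and by $\gamma$ the standard Gaussian law. We put $\dtv(P,Q):=\sup_A|P(A)-Q(A)|$, and use the same symbol for random elements with laws $P$ and $Q$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $\mathbb S^{m}$ is the unit sphere of $\R^{m+1}$. Positive constants $C,c$ may change from line to line. They depend on the one-dimensional laws involved, but never on the dimensions.

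\subsection{Main results}
\begin{definition}[Conditions $\Cond$]
The entries of the matrix are i.i.d., have mean zero and variance one, and have finite moments of all orders.
\end{definition}

\begin{definition}[Conditions $\CondTwo$]
Conditions $\Cond$ hold, and the entries have a density $f=e^{-U}$ with $U\in C^\infty(\R)$ and $\sup|U^{(p)}|<\infty$ for every $p\ge2$.
\end{definition}

No convexity is assumed, and $f$ need not be close to the Gaussian density. Examples are the logistic law and any bounded variable plus an arbitrarily small independent Gaussian one, after standardization.

The diagonal $\D$ consists of $n$ independent sums of i.i.d.\ variables, and it remembers $\mu_4$. It is therefore natural to compare $\RS$ with
\[
\oS:=\D^{1/2}\RR_G\D^{1/2},\qquad \RR_G\text{ independent of }\D .
\]
This is the Gram matrix obtained by giving each row of $\X$ an independent uniform direction while keeping its length. Let
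\[
\ell:=\begin{cases}3,&\mu_3\ne0,\\ 4,&\mu_3=0,\ \mu_4\ne3,\\ 5,&\mu_3=0,\ \mu_4=3.\end{cases}
\]

\begin{theorem}\label{th:main}
Under conditions $\CondTwo$ there are constants $C_0,C,c>0$, depending only on $\nu$, such that for all $N\ge C_0n$
\begin{equation}\label{main}
\dtv(\RR,\RR_G)\le\dtv(\RS,\oS)\le C\,nN^{1-\ell/2}.
\end{equation}
If $\ell\le4$ and $n\ge2$, then also $\dtv(\RS,\oS)\ge c\min(1,n^2N^{2-\ell})$.
\end{theorem}

So the correlation matrix is universal for every such law when $N\gg n^2$, and for every symmetric one when $N\gg n$. With four Gaussian moments it is universal throughout the range $N\ge C_0n$. Our second result concerns the Wishart law itself.

\begin{theorem}\label{th:wishart}
Assume $\CondTwo$, and let $N\ge C_0n$ with $C_0=C_0(\nu)$ large enough. If $\mu_4=3$, then
\begin{equation}\label{wishart}
\dtv(\RS,\RS_G)\le C\Big(|\mu_3|\frac n{\sqrt N}+|\mu_6-15|\sqrt{\frac nN}+\frac1{\sqrt N}\Big).
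\end{equation}
For $N\to\infty$ and $2\le n\le N/C_0$, we have $\dtv(\RS,\RS_G)\to0$ if and only if
\begin{equation}\label{iff}
\mu_4=3,\qquad \mu_3\frac{n^2}N\to0,\qquad(\mu_6-15)\frac nN\to0 .
\end{equation}
\end{theorem}

\begin{remark}
1. Some regularity is necessary, since for discrete entries $\RS$ and $\RS_G$ are mutually singular. The constant $C_0$ must also depend on $\nu$; see Lemma~\ref{lem:C0}.

\noindent 2. We do not determine the best $C_0$, and we do not treat densities with jumps. Our moment assumptions are stronger than those of \cite{GNT}.
\end{remark}

\subsection{Sketch of the proof of Theorem~\ref{th:main}}
\begin{enumerate}
\item We exchange the columns of $\X$ one at a time, following Lindeberg, but measure each step in total variation. The only smoothing available comes from the other columns. If $w$ is a unit vector in their kernel, then $\X\X\tp+xx\tp$ is the Gram matrix of $\X+xw\tp$. For random $w$ the column $x$ is thus hidden in an unknown direction. A second moment computation shows that only the first few moments of its coordinates remain visible (Theorem~\ref{th:column}).
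\item If $\mu_4\ne3$, a column cannot simply be made Gaussian. We replace it by a column which is entirely Gaussian with a small fixed probability, and otherwise has a compensating law. The terms linear in $\nu-\gamma$ then cancel.
\item A positive proportion of the columns is now Gaussian, so each row has a spherically symmetric part. We enlarge this part one coordinate at a time, keeping the lengths of the rows (Theorem~\ref{th:sphere}).
\end{enumerate}
Second moment bounds for mixtures are a standard tool. For a non-Gaussian direction hidden in Gaussian data, with matched moments, see \cite{DKS}. For spiked matrices, with truncation and non-Gaussian noise, see \cite{PWBM}, and for Wishart matrices see \cite{BBH}. Splitting the law according to random labels, in step (2), was suggested by \cite{Agg,GNT}.

\subsection{Applications of the main results}
\subsubsection{Local law and rigidity}
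Under \eqref{iff} there is a coupling with $\RS=\RS_G$ with probability $1-o(1)$. Hence every limit theorem in distribution for Wishart matrices holds for $\RS$, and so does every bound valid with probability $1-o(1)$, with the same constants. This includes local laws and rigidity. It equally includes statistics which are not spectral, such as extreme eigenvalues over all submatrices of a given size. Theorem~\ref{th:main} gives the same transfer for correlation matrices.

\subsubsection{Delocalization of eigenvectors}
Let $\Lambda$ be the vector of ordered eigenvalues of $\RS$. Let ${\bf U}=[u_{jk}]$ be the orthogonal matrix of eigenvectors, each taken with an independent uniform sign.

\begin{corollary}
Under the assumptions of Theorem~\ref{th:wishart} and \eqref{iff},
\[
\dtv\big((\Lambda,{\bf U}),(\Lambda_G,{\bf O})\big)\to0,
\]
where $\Lambda_G$ is the spectrum of $\RS_G$ and ${\bf O}$ is an independent Haar orthogonal matrix. If also $n\to\infty$, then $\sqrt{n/\log n}\,\max_{j,k}|u_{jk}|\to2$ in probability.
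\end{corollary}

The first claim follows from the orthogonal invariance of $\RS_G$. The second is the result of Jiang \cite{Jiang} for Haar matrices, transferred by the first. For results on the largest eigenvector entries of Wigner matrices see \cite{Osman}.

\subsubsection{Discrete entries and matrix denoising}
If noise is added to $\RS$, no density is needed. Let $\W$ be an independent symmetric matrix with density proportional to $\exp(-\frac14\Tr\W^2)$. Let $I_\nu(\lambda)$ be the mutual information between $\RS$ and
\[
\Y:=\sqrt{\lambda/n}\,\RS+\W .
\]
For $N$ proportional to $n$ this is the extensive-rank denoising model \cite{MKMZ}, and $I_\nu$ is of order $n^2$. It has been conjectured that there is a phase in which $I_\nu$ and the optimal estimation error do not depend on $\nu$ to leading order; see \cite{BCKO,Sem}. For slowly growing rank the mutual information was computed in \cite{BKR}.

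\begin{theorem}\label{th:denoise}
Assume $\Cond$ and $\E e^{tX_{11}}\le e^{\kappa t^2/2}$ for all $t\in\R$. Fix $\alpha>0$ and $0<\lambda<1/\kappa$. There is $C=C(\nu,\alpha,\lambda)$ such that for $n\ge2$ and $N\le\alpha n$
\[
|I_\nu(\lambda)-I_\gamma(\lambda)|\le Cn^{7/4}\log n .
\]
\end{theorem}

For Rademacher entries this covers all $\lambda<1$ and all $\alpha$. The function $I_\nu$ is concave, and its derivative is $(4n)^{-1}\E\|\RS-\E(\RS|\Y)\|_2^2=O(n^2)$; see \cite{GSV}. Hence the optimal mean square errors for $\nu$ and $\gamma$, divided by $n^3$, differ by $o(1)$ in $L^1((0,1/\kappa),d\lambda)$. We do not locate the boundary of the universal phase.

\section{Proof of the main result}\label{sec:main}

Let $\X$ be an $n\times m$ random matrix. For a finite signed measure $\Delta$ on $\R^n$ put
\[
\|\Delta\|_{\X}:=\sup_{|\psi|\le1}\Big|\int\E\psi(\X\X\tp+xx\tp)\,\Delta(dx)\Big| .
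\]
Suppose that a matrix with independent columns contains $\X$, and that the law of one further column is changed by $\Delta$. Conditioning on the remaining columns shows that the law of the Gram matrix changes by at most $\|\Delta\|_\X$ in total variation.

Let $\sigma$ be a signed measure on $\R$ with a density and with finite absolute moments of all orders. We say that $\sigma$ \emph{has order} $r$ if $\int s^p\sigma(ds)=0$ for $0\le p<r$. For such $\sigma$, and for a probability measure $\tau$, define
\[
\mathcal A(\sigma):=\sum_{j=1}^n\gamma^{\otimes(j-1)}\otimes\sigma\otimes\gamma^{\otimes(n-j)},\qquad
\mathcal B(\tau):=\tau^{\otimes n}-\gamma^{\otimes n}-\mathcal A(\tau-\gamma).
\]
The following two estimates are proved in Sections~\ref{sec:column} and~\ref{sec:sphere}.

\begin{theorem}\label{th:column}
Let the $n\times m$ matrix $\X$ satisfy $\CondTwo$, and let $\sigma$ have order $r$, where $3\le r\le10$. There are $C_0,C$, depending on $f$ and $\sigma$, such that for $m\ge C_0n$
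\[
\|\mathcal A(\sigma)\|_\X\le Cn^{1/2}m^{-r/4}.
\]
If $\tau=\gamma+\sigma$ is a probability measure, then also $\|\mathcal B(\tau)\|_\X\le Cn\,m^{-r/2}$.
\end{theorem}

\begin{theorem}\label{th:sphere}
Let the probability measure $\tau$ have a bounded, compactly supported density which is bounded away from zero on $[-1,1]$. Suppose that $\tau-\gamma$ has order $\ell\in\{3,4,5\}$, and let $\theta>0$. Consider an $n\times N$ matrix with independent entries, of law $\gamma$ in the first $k_0\ge\theta N/2$ columns and of law $\tau$ in the others. There are $C_0,C$, depending on $\tau$ and $\theta$, such that for $N\ge C_0n$ its Gram matrix satisfies $\dtv(\RS,\oS)\le CnN^{1-\ell/2}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:wishart}]
Replace the columns by Gaussian ones, one at a time. At each step at least $m=\lfloor(N-1)/2\rfloor$ of the other columns have a common law, either $\nu^{\otimes n}$ or $\gamma^{\otimes n}$. They form a matrix satisfying $\CondTwo$.

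Split $\nu-\gamma$ into its even and odd parts $\sigma_e$ and $\sigma_o$. Then
\[
\nu^{\otimes n}-\gamma^{\otimes n}=\mathcal A(\sigma_o)+\mathcal A(\sigma_e)+\mathcal B(\nu).
\]
The map $x\mapsto-x$ changes the sign of $\mathcal A(\sigma_o)$ and preserves $xx\tp$, so this term contributes nothing. Let $\mu_4=3$. Then $\sigma_e$ has order $6$, and order $8$ if $\mu_6=15$. The measure $\nu-\gamma$ has order $3$, and order $5$ if $\mu_3=0$. Summing the bounds of Theorem~\ref{th:column} over the $N$ steps gives \eqref{wishart}. The necessity of \eqref{iff} is shown in Section~\ref{sec:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $L$ large and $\theta>0$ small. Let $q$ be the polynomial of degree at most $9$ such that
\[
\int_{-1}^1s^pq(s)\,ds=\int_{|s|>L}s^pf(s)\,ds-\theta\int s^p\gamma(ds),\qquad 0\le p\le9 .
\]
The right-hand sides tend to zero as $L\to\infty$ and $\theta\to0$. We may therefore fix $L$ and $\theta$ so that $|q|\le f/2$ on $[-1,1]$. Let $\tau$ have the density $(1-\theta)^{-1}(f\one_{[-L,L]}+q\one_{[-1,1]})$. Then $\sigma:=\nu-(1-\theta)\tau-\theta\gamma$ has order $10$, and $\tau$ satisfies the assumptions of Theorem~\ref{th:sphere}.

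Consider the column law $\mathcal M:=(1-\theta)\tau^{\otimes n}+\theta\gamma^{\otimes n}$. We have
\[
\nu^{\otimes n}-\mathcal M=\mathcal A(\sigma)+\mathcal B(\nu)-(1-\theta)\mathcal B(\tau).
\]
Replace the columns of $\X$, one at a time, by independent columns of law $\mathcal M$. During the first half of the steps we apply Theorem~\ref{th:column} with the columns not yet replaced. During the second half we condition on which of the replaced columns are Gaussian, and use those. There are at least $\theta N/4$ of them, except with probability $e^{-cN}$. The final Gram matrix $\RS'$ therefore satisfies
\[
\dtv(\RS,\RS')\le CN\big(n^{1/2}N^{-5/2}+nN^{-\ell/2}+e^{-cN}\big)\le CnN^{1-\ell/2}.
\]

Except with probability $e^{-cN}$, at least $\theta N/2$ columns of the final matrix are Gaussian. Conditioning on their positions and applying Theorem~\ref{th:sphere}, we get $\dtv(\RS',\oS{}')\le CnN^{1-\ell/2}$. The map $\RS\mapsto\oS$ is a Markov kernel, so $\dtv(\oS{}',\oS)\le\dtv(\RS',\RS)$. The triangle inequality gives the second bound in \eqref{main}. The first holds because $\RR$ is a function of $\RS$. The lower bound is proved in Section~\ref{sec:lower}.
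\end{proof}

\section{Bounds for the contribution of one column}\label{sec:column}

Here we prove Theorem~\ref{th:column}. Let $\Delta$ be $\mathcal A(\sigma)$ or $\mathcal B(\tau)$; we identify it with its density. We may assume that $m$ is large. The constant $\delta>0$ below will be chosen small, and then $C_0$ will be chosen large.

\subsection{Truncation}
We shall repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] The measure $|\Delta|$ is at most a sum of $n+2$ product measures. In each of them all factors equal $\gamma$ or $\tau$, except for at most one factor $|\sigma|$.
\end{itemize}
Put $\eta:=10^{-4}$ and
\[
\mathcal Q:=[-m^\eta,m^\eta]^n,\qquad
\mathcal E:=\Big\{x\in\mathcal Q:\sum_j(1+|x_j|)^6\le\delta m\Big\},\qquad \Delta_0:=\Delta\one_{\mathcal E}.
\]
If $C_0$ is large in terms of $\delta$, then
\begin{equation}\label{trunc}
|\Delta|(\mathcal Q^c)\le Cm^{-10},\qquad|\Delta|(\mathcal Q\setminus\mathcal E)\le Ce^{-m^{9/10}}.
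\end{equation}
The first bound is Markov's inequality. For the second, note that on $\mathcal Q$ each summand $(1+|x_j|)^6$ is at most $M:=64m^{6\eta}$. By $(*)$, the integral of $\exp(M^{-1}\sum_j(1+|x_j|)^6)$ over $\mathcal Q$ against $|\Delta|$ is at most $Cne^{Cn/M}$. Now apply Markov's inequality again.

Call $u\in\mathbb S^m$ \emph{flat} if $\sum_ku_k^{30}\le C_1m^{-14}$, where $C_1$ is a large absolute constant. Let $u$ be uniform on the unit sphere of a subspace of dimension at least $m/2$. Then $\E u_k^{30}\le Cm^{-15}$, and the $\ell^{30}$-norm is $1$-Lipschitz. By concentration on the sphere,
\begin{equation}\label{flat}
\mathbb P(u\text{ is not flat})\le Ce^{-cm^{1/15}}.
\end{equation}
We write a flat vector as
\[
u=\beta^{-1}(w,a),\qquad w\in\mathbb S^{m-1},\qquad\beta=\sqrt{1+a^2},\qquad\text{and put } b:=a+\beta .
\]
Then $|a|\le1$, and H\"older's inequality gives
\begin{equation}\label{lp}
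\sum_k|w_k|^p\le Cm^{1-p/2},\qquad2\le p\le30 .
\end{equation}

\subsection{Reduction to a scalar kernel}
Let $u,u'$ be flat, with parameters $w,a,\beta,b$ and $w',a',\beta',b'$. Assume that $\rho:=\langle w,w'\rangle\ne\pm1$. For a Schwartz function $h$ on $\R^m$, let $\Pi h$ be the continuous density on $\R^2$ of the image of $h(y)\,dy$ under $y\mapsto(\langle y,w\rangle,\langle y,w'\rangle)$.

Put $F(y):=\prod_kf(y_k)$. This is a Schwartz function, because $\CondTwo$ implies that $s^pf^{(q)}(s)$ is integrable for all $p,q$. Define
\begin{align*}
\Theta_{s,t}(y)&:=\sum_{k=1}^m\int_0^{bsw_k}\!\!\int_0^{b'tw_k'}U''(y_k+\xi+\xi')\,d\xi'\,d\xi,\\
K(s,t)&:=2\pi\beta\beta'\;\Pi\big[Fe^{\Theta_{s,t}}\big]\big(-as-\rho b't,\,-a't-\rho bs\big)\ge0,\\
J&:=\iint\prod_{j=1}^nK(x_j,x_j')\,\Delta_0(dx)\,\Delta_0(dx').
\end{align*}
Let $\E_*$ denote integration over independent uniform $u,u'\in\mathbb S^m$, restricted to the event that both are flat.

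\begin{lemma}\label{lem:second}
We have $\|\Delta\|_\X\le Cm^{-10}+C(\E_*|J|)^{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{trunc} we may replace $\Delta$ by $\Delta_0$. Let $\Z:=[\X,x]$. Given $\Z$, choose $u$ uniformly on the unit sphere of $\ker\Z$. By \eqref{flat} we may discard the event that $u$ is not flat.

Since $b^2-2ab=1$, the map $(\xi,s)\mapsto\xi+bsw$ is an isometry of $u^\perp$ onto $\R^m$. Applying it to the rows of $\Z$ gives the matrix $\Y=\X+bxw\tp$. It satisfies
\[
\Y\Y\tp=\Z\Z\tp=\X\X\tp+xx\tp,\qquad x=\beta^{-1}\Y w .
\]
Let $F_n$ be the density of $\X$, and put
\[
D_u(\Y):=\Delta_0(\beta^{-1}\Y w)\,F_n(\Y-b\beta^{-1}\Y ww\tp),\qquad D:=\E\big[D_u\one[u\text{ flat}]\big],
\]
where now $u$ is uniform on $\mathbb S^m$. By Lemma~\ref{lem:BP}, the quantity to be estimated is
\[
c_{m,n}\int\psi(\Y\Y\tp)\det(\Y\Y\tp)^{1/2}D(\Y)\,d\Y .
\]
The Cauchy--Binet formula gives $\E\det\X\X\tp=m!/(m-n)!$. By the Cauchy--Schwarz inequality, the square of the last display is at most
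\begin{equation}\label{CS}
c_{m,n}^2\frac{m!}{(m-n)!}\;\E_*\int\frac{D_uD_{u'}}{F_n}\,d\Y .
\end{equation}
Fubini's theorem applies here by \eqref{crude} below.

In each row $y$ of $\Y$ fix $\langle y,w\rangle=\beta s$ and $\langle y,w'\rangle=\beta't$. This row contributes the factor $F(y-bsw)F(y-b'tw')/F(y)$. After the shift $y\to y+bsw+b'tw'$ the factor becomes $F(y)e^{\Theta_{s,t}(y)}$, and the constraints become
\[
\langle y,w\rangle=-as-\rho b't,\qquad\langle y,w'\rangle=-a't-\rho bs .
\]
Hence the integral in \eqref{CS} equals $(2\pi)^{-n}J$. Finally, by the duplication formula,
\[
\frac{c_{m,n}^2}{(2\pi)^n}\frac{m!}{(m-n)!}
=\frac{\Gamma(\frac m2+1)}{\Gamma(\frac{m+1}2)}\cdot\frac{\Gamma(\frac{m-n+1}2)}{\Gamma(\frac{m-n}2+1)}\le C.\qedhere
\]
\end{proof}

\subsection{Estimate of the kernel}
For Gaussian $f$ and $a=a'=0$, the function $K$ is Mehler's kernel with parameter $\rho$. In general the role of $\rho$ is played by
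\[
\ve:=m^{-1/2}+|a|+|a'|+\sum_{p=1}^{10}m^{(p-1)/2}\Big(\Big|\sum_kw_k^pw_k'\Big|+\Big|\sum_kw_k(w_k')^p\Big|\Big).
\]
Note that $|\rho|\le\ve$. By \eqref{lp}, each term of the sum over $p$ is a linear form of bounded norm in one of $w,w'$ when the other is fixed. Also $|a|\le2|u_{m+1}|$. Linear forms on the sphere are sub-Gaussian on the scale $m^{-1/2}$. Hence there is an absolute constant $c_0>0$ with
\begin{equation}\label{subg}
\E_*e^{c_0m\ve^2}\le C .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $u,u'$ be flat and put $\varrho:=1+|s|+|t|$. Then
\begin{equation}\label{crude}
K(s,t)\le C(1-\rho^2)^{-1}e^{C|st|}.
\end{equation}
If $\ve\le1/2$ and $\varrho\le\sqrt m$, then
\begin{gather}
|\partial_s^pK|+|\partial_t^pK|\le C\ve^p\varrho^{66}e^{C\ve\varrho^3},\qquad0\le p\le10,\label{deriv}\\
|K(0,0)-1|\le C\ve^2.\label{zero}
\end{gather}
\end{lemma}

\begin{proof}
Let $v,v'$ be the basis of $\operatorname{span}(w,w')$ dual to $w,w'$. Both vectors have length $(1-\rho^2)^{-1/2}$. The partial derivatives of $\Pi h$ are $\Pi[\partial_vh]$ and $\Pi[\partial_{v'}h]$, so
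\begin{equation}\label{sob}
\sup|\Pi h|\le\|\partial_v\partial_{v'}h\|_{L^1(dy)}.
\end{equation}
Let $y$ be random with density $F$. The variables $U'(y_k)$ are independent and centered, and have all moments. Hence $\|\partial_v\partial_{v'}F\|_{L^1(dy)}\le C|v||v'|$. Since $|\Theta|\le C|st|$, this proves \eqref{crude}.

Now let $\ve\le1/2$. Put $\omega_k:=|w_k|+|w_k'|$, so that $|v_k|+|v_k'|\le C\omega_k$. Write $\partial^q$ for any product of $q\le12$ derivatives in the directions $v,v'$. Let $\|\cdot\|_{(i)}$ be the $L^i$-norm with respect to $F(y)\,dy$, for an arbitrary fixed $i$. We have
\begin{equation}\label{logF}
\|\partial^q\log F\|_{(i)}\le C,\qquad q\ge1 .
\end{equation}
For $q=1$ this is Rosenthal's inequality. For $q\ge2$ it follows from the boundedness of $U^{(q)}$.

Next we claim that
\begin{equation}\label{theta}
\|\partial^q\partial_s^p\partial_t\Theta\|_{(i)}\le C\varrho\,\ve^p,\qquad1\le p\le10 .
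\end{equation}
We have
\[
\partial_s^p\partial_t\Theta=b^pb'\sum_kw_k^pw_k'\,U^{(p+1)}(y_k+bsw_k+b'tw_k').
\]
If $q\ge1$, the derivative $\partial^q$ of this sum is at most $C\sum_k\omega_k^{p+2}\le Cm^{-p/2}$ in modulus. If $q=0$, we replace the argument of $U^{(p+1)}$ by $y_k$, with an error at most $C\varrho m^{-p/2}$. The mean of the resulting sum is at most $C|\sum_kw_k^pw_k'|\le C\ve^p$ in modulus. Its centered part has norm at most $C(\sum_k\omega_k^{2p+2})^{1/2}\le Cm^{-p/2}$. This proves \eqref{theta}.

Since $\Theta$ vanishes when $st=0$, integration of \eqref{theta} gives
\begin{equation}\label{theta2}
\|\partial^q\partial_s^p\Theta\|_{(i)}\le C\varrho^3\ve^{\max(p,1)},\qquad0\le p\le10 .
\end{equation}
The summands of $\Theta$ are independent and bounded by $C\varrho^2\omega_k^2$. Hoeffding's lemma and \eqref{theta2} yield
\begin{equation}\label{expo}
\E e^{2\Theta}\le\exp(C\ve\varrho^3+C\varrho^4/m)\le\exp(C\ve\varrho^3).
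\end{equation}

The function $\partial^q\partial_s^p(Fe^\Theta)$ equals $Fe^\Theta$ times a finite sum of products. Each product has at most $22$ factors, of the types in \eqref{logF} and \eqref{theta2}, and carries $p$ derivatives in $s$ in total. By H\"older's inequality and \eqref{expo},
\[
\|\partial^q\partial_s^p(Fe^\Theta)\|_{L^1(dy)}\le C\ve^p\varrho^{66}e^{C\ve\varrho^3}.
\]
When $K$ is differentiated in $s$, each derivative falls either on $e^\Theta$ or on the point where $\Pi$ is evaluated. In the second case it produces the operator $-a\partial_v-\rho b\,\partial_{v'}$, whose coefficients are $O(\ve)$. So \eqref{sob} gives \eqref{deriv} for $\partial_s^pK$. The bound for $\partial_t^pK$ is symmetric.

It remains to prove \eqref{zero}. By Fourier inversion,
\[
K(0,0)=\frac{\beta\beta'}{2\pi}\int_{\R^2}\operatorname{Re}\varphi(\xi)\,d\xi,\qquad
\varphi(\xi):=\E e^{\mathrm i\langle y,\zeta\rangle},\quad\zeta:=\xi_1w+\xi_2w' .
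\]
By \eqref{logF} and integration by parts, $|\varphi(\xi)|\le C|\xi|^{-12}$. So the region $|\xi|>m^{1/10}$ contributes $O(1/m)$. In the remaining region \eqref{lp} gives
\[
\log\varphi(\xi)=-\frac{|\zeta|^2}2-\frac{\mathrm i\mu_3}6\sum_k\zeta_k^3+O\Big(\frac{|\xi|^4}m\Big),\qquad
\Big|\sum_k\zeta_k^3\Big|\le\frac{C|\xi|^3}{\sqrt m}.
\]
Therefore $\operatorname{Re}\varphi=e^{-|\zeta|^2/2}\big(1+O((|\xi|^4+|\xi|^6)/m)\big)$. Integrating, we find $K(0,0)=\beta\beta'(1-\rho^2)^{-1/2}+O(1/m)$, which implies \eqref{zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:column}]
We estimate $\E_*|J|$ separately in three ranges of $\ve$. For $\ve\le1/2$ and $|s|,|t|\le m^\eta$, Lemma~\ref{lem:kernel} and Taylor's formula give
\begin{equation}\label{taylor}
K(s,t)=1+t\,\partial_tK(0,0)+s\,\partial_sK(0,t)+O\big(\ve^2\varrho^{68}e^{C\ve\varrho^3}\big).
\end{equation}

\emph{The range $\ve>1/2$.} For $x,x'\in\mathcal E$ we have $\sum_j|x_jx_j'|\le\delta m$. Hence \eqref{crude} gives
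\[
|J|\le C^ne^{C\delta m}(1-\rho^2)^{-n}.
\]
The density of $\rho$ is proportional to $(1-\rho^2)^{(m-3)/2}$, so $\E_*(1-\rho^2)^{-2n}\le C$. By \eqref{subg} and the Cauchy--Schwarz inequality, this range contributes at most $Ce^{-cm}$ if $\delta$ and $1/C_0$ are small.

\emph{The range $m^{-1/4}<\ve\le1/2$.} Let $\chi(s):=\exp(-\ve^2(1+|s|)^6)\one[|s|\le m^\eta]$. Then
\[
\one_{\mathcal E}(x)\le e^{\delta m\ve^2}\prod_j\chi(x_j),\qquad\chi(s)\chi(t)e^{C\ve\varrho^3}\le C .
\]
For $\tau_1,\tau_2\in\{\gamma,\tau\}$ we have $|\int s\chi(s)\,\tau_i(ds)|\le C\ve^2$, because $\tau_i$ is centered. So \eqref{taylor} implies
\[
\iint K(s,t)\chi(s)\chi(t)\,\tau_1(ds)\,\tau_2(dt)\le1+C\ve^2 .
\]
If one or both measures are replaced by $|\sigma|$, the integral is at most $C$. By $(*)$,
\[
|J|\le Cn^2\exp\big((2\delta m+Cn)\ve^2\big)\le Cn^2e^{c_0m\ve^2/2}.
\]
By \eqref{subg}, this range contributes at most $Ce^{-c\sqrt m}$.

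\emph{The range $\ve\le m^{-1/4}$.} Here $\ve\varrho^3\le1$ for $|s|,|t|\le m^\eta$, and \eqref{taylor} gives $K\le1+m^{-1/5}$. Thus $\prod_jK(x_j,x'_j)\le e^{m^{4/5}}$ on $\mathcal Q\times\mathcal Q$. By \eqref{trunc} we may replace $\Delta_0$ by $\Delta\one_{\mathcal Q}$ in $J$, with an error $O(e^{-\sqrt m})$. Call the result $J'$.

Put $\sigma_0:=\gamma$, $\sigma_1:=\sigma$, and
\[
a_{ij}:=\iint_{|s|,|t|\le m^\eta}K(s,t)\,\sigma_i(ds)\,\sigma_j(dt).
\]
By \eqref{taylor}, $0\le a_{00}\le1+C\ve^2$. For the other coefficients, expand $K$ to order $r$ in a variable which is integrated against $\sigma$. The truncated moments of $\sigma$ of orders less than $r$ are $O(m^{-10})$, and the remainder is controlled by \eqref{deriv}. This gives
\[
|a_{10}|+|a_{01}|+|a_{11}|\le C\ve^r .
\]

The integral of $\prod_jK(x_j,x_j')$ over $\mathcal Q\times\mathcal Q$ against $(\gamma+z\sigma)^{\otimes n}\otimes(\gamma+z'\sigma)^{\otimes n}$ equals
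\begin{equation}\label{gen}
(a_{00}+za_{10}+z'a_{01}+zz'a_{11})^n .
\end{equation}
If $\Delta=\mathcal A(\sigma)$, then $J'$ is the coefficient of $zz'$ in \eqref{gen}, and
\[
|J'|\le C(n\ve^r+n^2\ve^{2r})e^{Cn\ve^2}.
\]
If $\Delta=\mathcal B(\tau)$, then $J'$ is the sum of the coefficients of $z^p(z')^q$ with $p,q\ge2$. Each such term contains at least two factors different from $a_{00}$, so
\[
|J'|\le Cn^2\ve^{2r}e^{Cn\ve^2}.
\]
By \eqref{subg}, we conclude that $\E_*|J|\le Cnm^{-r/2}$ in the first case and $\E_*|J|\le Cn^2m^{-r}$ in the second. Lemma~\ref{lem:second} completes the proof.
\end{proof}

\section{Estimate of the distance to spherical rows}\label{sec:sphere}

We now prove Theorem~\ref{th:sphere}. We need two classical identities; see \cite{Mul}. Let $\vartheta$ be uniform on $\mathbb S^{k-1}$. Let $Q_0,Q_1,\dots$ be the orthonormal polynomials of the law of $\vartheta_1$, and put $P_i:=Q_i/Q_i(1)$. For unit vectors $w,w'$ with $\rho=\langle w,w'\rangle$,
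\begin{equation}\label{FH}
\E Q_i(\langle\vartheta,w\rangle)Q_{i'}(\langle\vartheta,w'\rangle)=\one[i=i']P_i(\rho),\qquad
P_i(\rho)=\E\big(\rho+\mathrm i\sqrt{1-\rho^2}\,\vartheta_1'\big)^i,
\end{equation}
where $\vartheta'$ is uniform on $\mathbb S^{k-2}$. The complex number in the last formula has modulus at most one. Hence, uniformly in $i$,
\begin{equation}\label{Geg}
|P_i(\rho)|\le C(|\rho|+k^{-1/2})^{\min(i,\ell)}.
\end{equation}

\subsection{One step}
Let $\X^{[k]}$ be obtained by replacing, independently in each row, the first $k$ coordinates by a uniformly oriented vector of the same length. Then $\X^{[k_0]}$ has the law of the original matrix, and the Gram matrix of $\X^{[N]}$ has the law of $\oS$. So it suffices to show that the Gram matrices of $\X^{[k-1]}$ and $\X^{[k]}$ are at distance at most $CnN^{-\ell/2}$ for $k_0<k\le N$. The last $N-k$ columns are independent of the others and may be dropped.

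Consider one row of the original matrix. Let $x$ be its $k$-th entry, and let $R$ be the length of its first $k$ coordinates. Given $R$, the direction $\vartheta$ of the row is uniform in $\X^{[k]}$. In $\X^{[k-1]}$ it has a density $h_R(\vartheta_k)$ with respect to the uniform law, where
\[
h_R(s/R)=\frac{p(s|R)}{q_R(s)},\qquad q_R(s)=\frac{b_k}R\Big(1-\frac{s^2}{R^2}\Big)^{(k-3)/2}.
\]
Here $p(\cdot|R)$ is the conditional density of $x$, and $b_k$ is a normalizing constant of order $\sqrt k$.

Call $R$ \emph{typical} if $k/2\le R^2\le2k$. For other values of $R$ we redefine $h_R:=1$. By Bernstein's inequality this changes the law of the matrix by at most $Cne^{-cN}$.

Multiply $\X^{[k-1]}$ on the right by an independent Haar orthogonal matrix. The Gram matrix does not change. The density of the product with respect to the law of $\X^{[k]}$ is $\E_w\prod_{j\le n}h_{R_j}(\langle\vartheta^{(j)},w\rangle)$, where $w$ is uniform on $\mathbb S^{k-1}$ and $R_j\vartheta^{(j)}$ is the $j$-th row. By \eqref{FH}, the variance of this density is
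\begin{equation}\label{chi}
\E(1+H(\rho))^n-1,\qquad H:=\sum_{i\ge1}c_iP_i,
\end{equation}
where $\rho$ is the inner product of two independent uniform unit vectors and
\[
c_i:=\E\Big[\one[R\text{ typical}]\,\big(\E(Q_i(x/R)\,|\,R)\big)^2\Big].
\]

\subsection{Bounds for the coefficients}
\begin{lemma}\label{lem:coef}
We have $\sum_ic_i\le C$, and $c_i\le CN^{-(\ell-i)/2}$ for $1\le i<\ell$.
\end{lemma}

\begin{proof}
Let $T$ be the sum of $x^2$ and the squares of the $k_0$ Gaussian entries of the row. Since $R^2-T$ is independent of $(x,T)$, we may compute conditional expectations of functions of $(x,T)$ given $R$ by first conditioning on $T$. Writing $\tau(s)$ for the density of $\tau$, we have
\begin{equation}\label{cond}
p(s|T)\propto\tau(s)\,(1-s^2/T)_+^{k_0/2-1}e^{s^2/2}.
\end{equation}
The right-hand side is bounded above, and it is bounded below for $|s|\le\min(1,\sqrt{T/k_0})$. Hence $p(s|T)\le C\max(1,\sqrt{k_0/T})$. For typical $R$ we have $q_R\ge c$ on the support of $\tau$. By Parseval's identity and Jensen's inequality,
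\[
\sum_ic_i\le C\E\int p(s|R)^2ds\le C\E\int p(s|T)^2ds\le C .
\]

Put $\zeta:=T/k_0-1$, so that $\E\zeta^4\le CN^{-2}$. Let $m_p$ be the moments of $\tau$. For $|\zeta|\le1/2$, the factor multiplying $\tau(s)$ in \eqref{cond} equals $1+\zeta s^2/2+O(\zeta^2+1/N)$. Thus
\begin{equation}\label{mom}
\E(x^p|T)=m_p+\frac\zeta2(m_{p+2}-m_p)+O(\zeta^2+1/N),\qquad p\le4 .
\end{equation}
For $|\zeta|>1/2$ this is trivially true, because $x$ is bounded.

Each moment of $\sqrt k\vartheta_1$ is Gaussian up to $O(1/k)$. Hence, for $i\le4$ and typical $R$, the value $Q_i(x/R)$ differs from the $i$-th orthonormal Hermite polynomial at $x$ by $O(|R^2/k-1|+1/N)$. For $1\le i<\ell$ that polynomial has mean zero under $\tau$. So \eqref{mom} gives $c_i\le C/N$. This proves the claim whenever $\ell-i\le2$.

Two cases remain. If $\ell\ge4$, then $m_1=m_3=0$. Since $Q_1(x/R)=\sqrt k\,x/R$, formula \eqref{mom} gives $c_1\le CN^{-2}$.

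Finally let $\ell=5$, so that $m_4=3$. The value $Q_2(x/R)$ is a bounded multiple of $(kx^2-R^2)/R^2$. The entries of law $\tau$ are exchangeable given $R$, and therefore
\[
\E(kx^2-R^2\,|\,R)=\E\big((k_0+1)x^2-T\,\big|\,R\big).
\]
By \eqref{mom},
\[
\E\big((k_0+1)x^2-T\,\big|\,T\big)=(k_0+1)(1+\zeta)-k_0(1+\zeta)+O(N\zeta^2+1)=O(N\zeta^2+1).
\]
Hence $c_2\le CN^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sphere}]
Put $\ve:=|\rho|+N^{-1/2}$. By \eqref{Geg} and Lemma~\ref{lem:coef}, $|H|\le C\ve^\ell$. Moreover $1+H\ge0$, and $\E H(\rho)=0$ by orthogonality. So \eqref{chi} is at most
\[
\E\big(e^{nH}-1-nH\big)\le Cn^2\E\ve^{2\ell}e^{Cn\ve^2}\le Cn^2N^{-\ell},
\]
because $\sqrt N\ve$ is sub-Gaussian and $N\ge C_0n$. The total variation distance is at most the square root of \eqref{chi}. Summation over $k$ proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{th:denoise}}

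We again replace the columns by Gaussian ones, one at a time, and we may assume that $n$ is large. Let $p$ and $q$ be the densities of $\Y$ at two consecutive stages, in either order. The mutual information equals $\mathcal H(\Y)-\mathcal H(\W)$, where $\mathcal H$ is differential entropy. It therefore suffices to prove
\begin{equation}\label{ent}
\mathcal H(p)-\mathcal H(q)\le Cn^{3/4}\log n .
\end{equation}

\subsection{Bound for the total variation}
We show that $\dtv(p,q)\le Cn^{-1/2}$. By conditioning on the other columns, we may assume that $\Y=\sqrt{\lambda/n}\,xx\tp+\W$.

Note that $\kappa\ge1$, and fix $1<A<1/(\lambda\kappa)$. Let $\Delta_0$ be the restriction of $\nu^{\otimes n}-\gamma^{\otimes n}$ to $\{|x|^2\le An\}$. The discarded mass is at most $Ce^{-cn}$. The likelihood ratios of two spikes $x,x'$ with respect to $\W$ have inner product $\exp(\lambda\langle x,x'\rangle^2/2n)$. Hence, with $\rho$ a centered Gaussian variable of variance $\lambda/n$,
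\[
\dtv(p,q)^2\le Ce^{-cn}+\E\iint e^{\rho\langle x,x'\rangle}\Delta_0(dx)\,\Delta_0(dx').
\]
The double integral is at most $4e^{\kappa An\rho^2/2}$ in modulus. So the range $|\rho|>n^{-1/4}$ contributes $O(e^{-c\sqrt n})$.

For $|\rho|\le n^{-1/4}$ we remove the truncation. By the Cauchy--Schwarz inequality the error is $O(e^{-cn+C\sqrt n})$. We then use \eqref{gen} with $K(s,t)=e^{\rho st}$, $\sigma=\nu-\gamma$, and integrals over $\R^2$. In this case
\[
a_{00}=(1-\rho^2)^{-1/2},\qquad a_{10}=a_{01}=O(|\rho|^3),\qquad a_{11}=\mu_3^2\rho^3/6+O(\rho^4).
\]
The double integral equals $na_{11}a_{00}^{n-1}+O(n^2\rho^6e^{An\rho^2/2})$. The term with $\rho^3$ is odd and has mean zero. What remains is at most $C\E(n\rho^4+n^2\rho^6)e^{An\rho^2/2}\le C/n$.

\subsection{Bound for the entropy}
Choose $L$ so that $\|\X\|\le L\sqrt n$ with probability at least $1-e^{-n}$, at every stage. Let $\til q$ be the density of $\Y$, at the stage corresponding to $q$, conditioned on this event. The relative entropy between $\W+\M$ and $\W+\M'$ is $\frac14\|\M-\M'\|_2^2$. By convexity, the relative entropy of $q$ with respect to $\til q$ is therefore at most $Cn^Ce^{-n/2}\le1$. With $\phi:=-\log\til q$, Gibbs' inequality gives
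\[
\mathcal H(p)-\mathcal H(q)\le\E_p\phi-\E_q\phi+1 .
\]
By Lemma~\ref{lem:meanvar}, the bound \eqref{ent} follows once we show that $\Var\phi(\Y)\le Cn^2\log^2n$ under both $p$ and $q$.

Up to a constant, $\phi(\Y)=\frac14\Tr\Y^2-\Phi(\Y)$. Here $\Phi$ is the logarithmic Laplace transform of the conditioned law of $\frac12\sqrt{\lambda/n}\,\RS$. Thus $\Phi$ is convex, and its gradient has operator norm at most $C\sqrt n$. Let $\Psi$ be either of these two convex functions, and put $\M:=\nabla\Psi(\Y)$. In both cases every moment of $\|\M\|/\sqrt n$ is bounded.

By convexity, $\Psi(\Y)-\Psi(\Y')\le\Tr\M(\Y-\Y')$. So changing $W_{jk}$ by $h$ decreases $\Psi$ by at most $2|hM_{jk}|$. Changing $X_{jk}$ by $h$ decreases it by at most $Cn^{-1/2}(|h(\M\X)_{jk}|+h^2\|\M\|)$. The one-sided Efron--Stein inequality gives
\[
\Var\Psi(\Y)\le C\E\Big[(1+h_*)^4\big(\|\M\|_2^2+n^{-1}\|\M\X\|_2^2+N\|\M\|^2\big)\Big]\le Cn^2\log^2n,
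\]
where $h_*$ is the largest distance between an entry of $\X$ or $\W$ and its independent copy. This completes the proof. \qed

\appendix
\section{Auxiliary results}

\subsection{Two elementary lemmas}
The first lemma is a form of the Blaschke--Petkantschin formula.

\begin{lemma}\label{lem:BP}
Let $n<m$. For an $n\times(m+1)$ matrix $\Z$ of rank $n$, let $\E_\Z$ denote the average over unit vectors $u\in\ker\Z$. For every measurable $h\ge0$,
\[
\int\E_\Z h(\Z,u)\,d\Z=c_{m,n}\E\int_{\Z u=0}h(\Z,u)\det(\Z\Z\tp)^{1/2}d\Z,\qquad
c_{m,n}:=\pi^{n/2}\frac{\Gamma(\frac{m+1-n}2)}{\Gamma(\frac{m+1}2)}.
\]
On the right, $u$ is uniform on $\mathbb S^m$ and $d\Z$ is Lebesgue measure on $\{\Z u=0\}$.
\end{lemma}

\begin{proof}
It is enough to consider continuous $h$ with compact support in the set of matrices of rank $n$. For fixed $\Z$ and uniform $u$, the density of $\Z u$ at the origin is $c_{m,n}^{-1}\det(\Z\Z\tp)^{-1/2}$. Now integrate
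\[
(2t)^{-n}\,h(\Z,u)\det(\Z\Z\tp)^{1/2}\,\one[\|\Z u\|_\infty\le t]
\]
over $u$ and $\Z$ in both orders, and let $t\to0$.
\end{proof}

\begin{lemma}\label{lem:meanvar}
Suppose that $\Psi$ has variance at most $V$ under both $P$ and $Q$. Let $d:=|\E_P\Psi-\E_Q\Psi|$. Then $d^2\le(4V+d^2)\,\dtv(P,Q)$.
\end{lemma}

\begin{proof}
Subtract from $\Psi$ the average of its two means, and use
\[
d^2\le\int d|P-Q|\cdot\int\Psi^2\,d(P+Q).\qedhere
\]
\end{proof}

\subsection{Lower bounds}\label{sec:lower}
Let $\ell\in\{3,4\}$. For $x,y\in\R^N$ define
\begin{align*}
Z_3(x,y)&:=\langle x,y\rangle^3-\frac{3|x|^2|y|^2}{N+2}\langle x,y\rangle,\\
Z_4(x,y)&:=\langle x,y\rangle^4-\frac{6|x|^2|y|^2}{N+4}\langle x,y\rangle^2+\frac{3|x|^4|y|^4}{(N+2)(N+4)}.
\end{align*}
These polynomials are homogeneous and harmonic in each variable. Let $X_1,\dots,X_n$ be the rows of $\X$. The statistic $\Psi:=\sum_{i<j}Z_\ell(X_i,X_j)$ is a function of $\RS$. For $\oS$ and for $\RS_G$ its terms are centered and uncorrelated, so its variance is at most $Cn^2N^\ell$.

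Let $\kappa_\ell\ne0$ be the $\ell$-th cumulant of $\nu$. The lower moments of $\nu$ are Gaussian, and a homogeneous harmonic polynomial $h$ of degree $\ell$ has Gaussian mean zero. Hence $\E h(X_1)=\kappa_\ell\sum_kh(e_k)$, where $e_k$ are the coordinate vectors. It follows that
\[
\E\big(Z_\ell(X_1,X_2)\,\big|\,X_1\big)=\kappa_\ell\sum_kZ_\ell(X_1,e_k),\qquad
\E Z_\ell(X_1,X_2)=\kappa_\ell^2\,(N+O(1)).
\]
The conditional expectation has second moment $O(N^2)$. So for $\RS$ we have $\E\Psi\ge cn^2N$ and $\Var\Psi\le Cn^2N^\ell+Cn^3N^2\le Cn^2N^\ell$. By Lemma~\ref{lem:meanvar}, both $\dtv(\RS,\oS)$ and $\dtv(\RS,\RS_G)$ are at least $c\min(1,n^2N^{2-\ell})$. This completes the proof of Theorem~\ref{th:main}, and shows that the second condition in \eqref{iff} is necessary.

The first condition is necessary because $N^{-1/2}(S_{11}-N)$ is asymptotically Gaussian with variance $\mu_4-1$. If $\mu_4=3$, the statistic $\sum_j(S_{jj}-N)^3$ has mean $nN(\mu_6-7)$ and variance $O(nN^3)$. So Lemma~\ref{lem:meanvar} gives $\dtv(\RS,\RS_G)\ge cn/N$ when $\mu_6\ne15$. This completes the proof of Theorem~\ref{th:wishart}.

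\begin{lemma}\label{lem:C0}
For every $\alpha>1$ there is a law satisfying $\CondTwo$, with seven Gaussian moments, for which $\dtv(\RS,\RS_G)\to1$ along $N=\lfloor\alpha n\rfloor$.
\end{lemma}

\begin{proof}
Take $\X=\sqrt{1-t^2}\,\Xi+t\X_G$, where $\X_G$ is standard Gaussian. The entries of $\Xi$ are independent and follow the four-point Gauss--Hermite quadrature law. With probability $1-o(1)$,
\[
\|\RS-(1-t^2)\Xi\Xi\tp\|_2\le C_\alpha t\,n^{3/2},
\]
and $\Xi$ takes $4^{nN}$ values. By Stirling's formula, the Wishart density is at most $C_\alpha^{n^2}n^{-n(n+1)/4}$. So $\RS_G$ lies in a given ball of the above radius with probability at most $(C_\alpha t)^{n(n+1)/2}$. For small $t$ the union of the $4^{nN}$ balls has Wishart probability $o(1)$.
\end{proof}

\end{document}
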